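\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[Secondary Gromov--Witten classes]{Secondary Gromov--Witten classes and infinitely many monotone symplectic forms}
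\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smith and Ward found a simply-connected monotone 8-manifold with infinitely many cohomologous symplectic forms which are deformation equivalent but not isotopic. Their forms are all symplectomorphic. We show that in every even dimension at least $30$ there is a closed simply-connected manifold with infinitely many deformation equivalent monotone forms, no two of which are symplectomorphic. All but finitely many of these are non-K\"ahler. The construction uses a cocompact lattice in $SO(8,2)$. In every even dimension at least $6$ we also give simply-connected non-symplectomorphic examples without monotonicity, and non-isotopic examples on a Fano manifold. For the last statement the range of dimensions is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

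How much of a symplectic form on a closed manifold $X$ is determined by its cohomology class and its deformation class? Call two forms \emph{deformation equivalent} if they are joined by a path of symplectic forms, and \emph{isotopic} if the path can be chosen in a single cohomology class. By Moser's theorem isotopic forms are \emph{symplectomorphic}, meaning that one is the pullback of the other by a diffeomorphism. We call $\omega$ \emph{monotone} if $[\omega]=c_1(X,\omega)$ in $H^2(X;\bR)$.

McDuff \cite{McDuff} found cohomologous, deformation equivalent forms on $S^2\times S^2\times T^2$ which are not isotopic. By a blow-up construction she also obtained 8-dimensional examples which are not symplectomorphic. These manifolds are neither simply-connected nor monotone. Smith and Ward \cite{SW} recently gave non-isotopic examples with both properties, on the product of $S^2$ with a cubic 3-fold and in higher dimensions. Their forms are pullbacks of one K\"ahler form, so they define a single symplectic manifold. Our main result produces infinitely many.

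\begin{thm}\label{thm:main}
For every $n\ge 15$ there is a closed simply-connected $2n$-manifold with an infinite sequence of monotone symplectic forms which are cohomologous and deformation equivalent, but pairwise non-symplectomorphic.
\end{thm}

Fano manifolds of a given dimension form finitely many families \cite{KMM}, and by Moser's theorem each family gives one monotone symplectic manifold. Hence:

\begin{cor}\label{cor:nonKahler}
All but finitely many of the forms in Theorem \ref{thm:main} admit no compatible integrable complex structure.
\end{cor}

Non-K\"ahler monotone manifolds were first found by Reznikov \cite{Reznikov} and Fine--Panov \cite{FP}, as twistor spaces of hyperbolic manifolds. Those have infinite fundamental group, and we know of no earlier simply-connected examples.

Each half of the conclusion of Theorem \ref{thm:main} can already be achieved in dimension six.

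\begin{thm}\label{thm:six}
For every $n\ge3$ there is a closed simply-connected $2n$-manifold with an infinite sequence of symplectic forms which are cohomologous and deformation equivalent, but pairwise non-symplectomorphic.
\end{thm}

\begin{thm}\label{thm:fano}
Let $X$ be a general divisor of degree $(1,1,2)$ in $\bP^1\times\bP^1\times\bP^2$. For every $n\geq3$, the Fano manifold $X\times\bP^{n-3}$ has an infinite sequence of monotone K\"ahler forms which are cohomologous and deformation equivalent, but pairwise non-isotopic.
\end{thm}

The complex structure in Theorem \ref{thm:fano} varies with the form. This theorem settles the range of dimensions in which the phenomenon of \cite{SW} occurs: a monotone 4-manifold is a rational surface \cite{OO}, and there cohomologous deformation equivalent forms are isotopic \cite{McDuff:def}. Non-isotopic cohomologous forms do exist on irrational ruled surfaces \cite{LWXZ} and on $T^4$ \cite{LZ}, but those examples are again pullbacks of a single form.

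We do not know whether Theorem \ref{thm:main} holds for $3\le n\le14$, or Theorem \ref{thm:six} for $n=2$. For $n=3$, Theorem \ref{thm:main} would give non-K\"ahler monotone 6-manifolds, whose existence is a question of Fine and Panov \cite{FP}.

As in \cite{McDuff,SW}, our invariants measure how spheres of minimal area interact with a relation $x\cup x'=0$ in cohomology. They depend on a choice of primitive for $x\wedge x'$, and a diffeomorphism may change that choice. This is the effect detected in \cite{SW}. To distinguish forms up to diffeomorphism, we arrange that the choice does not matter.

For Theorem \ref{thm:main} we take a 2-sphere bundle over a monotone manifold $B$, and perform the family twist of \cite{SW} only near a divisor $E\subset B$. The twist is defined by a class in $H^3(E)$ which does not extend to $B$. It varies so slowly that it can be corrected to a symplectomorphism of a surrounding neck, and we reglue by the powers of this symplectomorphism. The base $B$ is a resolved orbifold quotient of a coadjoint orbit of $SO(8,2)$, modelled on the Kummer construction used in \cite{FP} for manifolds with $c_1=0$. Passing to a group of real rank two lets us kill the fundamental group with Margulis' normal subgroup theorem, while keeping the singular loci far apart. Theorem \ref{thm:six} uses braided symplectic tori, in the spirit of \cite{FS}. Theorem \ref{thm:fano} uses Gromov--Witten invariants of a mapping torus; compare \cite{LO,RB}.

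\medskip
\noindent\emph{Conventions.} Cohomology has real coefficients unless indicated, and integral classes are taken modulo torsion. We write $f_!$ for Gysin maps, and often omit pullbacks from the notation.

\section{Secondary evaluations}

\subsection{Families of spheres}

Let $X$ be a closed manifold and $A\in H_2(X;\bZ)$. A \emph{family of spheres} in class $A$ is an oriented $S^2$-bundle $\pi:\cE\to\cM$ over a compact manifold, with a map $\ev:\cE\to X$ representing $A$ on each fibre. Put $\kappa=\pi_!\ev^*$. The Gysin sequence breaks into short exact sequences
\[
0\to H^i(\cM)\xrightarrow{\pi^*}H^i(\cE)\xrightarrow{\pi_!}H^{i-2}(\cM)\to0 .
\]
Fix $x,x'\in H^2(X)$ with $xx'=0$ and $x(A)=0$. A \emph{trivialisation} of this relation is a choice of closed 2-forms representing $x$ and $x'$, denoted by the same letters, and of a 3-form $y$ with $dy=x\wedge x'$. On $\cE$ we can write $x=\pi^*\beta+d\lambda$ with $\beta$ closed. The form
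\[
w=y-\lambda\wedge x'
\]
satisfies $dw=\pi^*\beta\wedge x'$, and so $d\pi_!w=x'(A)\beta$.

\begin{defn}
If $x'(A)=0$, set $\fh=[\pi_!w]\in H^1(\cM)$. If $x'(A)\ne0$, then $\beta$ is exact, so we may take $\beta=0$, and we set
\[
\fu=[w]-x'(A)^{-1}\,(\pi^*\pi_![w])\cdot x'\in H^3(\cE).
\]
\end{defn}

These are versions of Steenrod's functional cup product \cite{Steenrod}. When $x=x'$ is pulled back from $S^2$, the class $\fh$ is McDuff's Hopf invariant in the cohomological form of \cite{SW}.

\begin{lem}\label{lem:choices}
The classes $\fh$ and $\fu$ do not depend on $\beta$ and $\lambda$, and are natural under pullback of families. Changing the trivialisation has the same effect as adding a closed 3-form on $X$ to $y$.
\end{lem}

\begin{proof}
Any other choice has the form $(\beta+d\mu,\ \lambda-\pi^*\mu+\pi^*\mu'+d\psi)$ with $\mu'$ closed. If $x'(A)=0$, this changes $\pi_!w$ by an exact form. If $x'(A)\neq0$ and $\beta$ is kept zero, it changes $[w]$ by an element of $\pi^*H^1(\cM)\cdot x'$, which does not affect $\fu$. Naturality follows.

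Replacing $(x,y,\lambda)$ by $(x+da,\,y+a\wedge x',\,\lambda+a)$ leaves $w$ unchanged. Replacing $(x',y)$ by $(x'+da,\,y+x\wedge a)$ adds $\pi^*\beta\wedge a+d(\lambda\wedge a)$ to $w$. The first term has zero fibre integral, and vanishes when $\beta=0$. Any two trivialisations differ by these two moves and the addition of a closed form to $y$.
\end{proof}

\subsection{Spheres of area one}\label{sec:areaone}

Now let $(X,\omega)$ be closed of dimension $2n$, with $[\omega]$ integral, and suppose that $\omega(A)=c_1(A)=1$. Spheres in class $A$ cannot bubble or be multiply covered. For generic tame $J$, the moduli space $\cM=\cM_A(J)$ of unparametrised spheres is therefore a closed oriented manifold of dimension $2n-4$, and it carries a universal family \cite{MS2}. Define
\begin{align*}
D_A&=\ev_!(1)\in H^2(X), & P_A&=\ev_!\pi^*\kappa(c_1^2)\in H^4(X),\\
H_A&=\ev_!\pi^*\fh\in H^3(X), & U_A&=\ev_!\bigl(\fu\cdot\pi^*\kappa(c_1^2)\bigr)\in H^7(X).
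\end{align*}
The second row requires a trivialised relation of the appropriate type. A generic path of almost complex structures gives a compact oriented bordism of families, over which all the integrands extend. So these classes are independent of $J$, and are natural under symplectomorphisms. By Gromov compactness, for a given $\omega$ only finitely many such $A$ have $D_A\ne0$ or $P_A\neq0$.

We will also use a $J$ which is \emph{clean}: $\cM_A(J)$ is a manifold whose tangent spaces are the kernels of the linearised operators, modulo reparametrisation. The cokernels then form the obstruction bundle. For a nearby regular $J$, the moduli space is the zero set of a transverse section of this bundle, and its universal family is homotopic to the restricted one; see \cite[\S7.2]{MS2}. Thus the four classes can be computed on $\cM_A(J)$ by inserting the Euler class of the obstruction bundle.

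For isotopy questions the following criterion is enough.

\begin{lem}\label{lem:torus}
Let $f$ be a diffeomorphism of $X$ acting trivially on cohomology. Let $T$ be its mapping torus, and $\vartheta\in H^1(T)$ the generator pulled back from $S^1$. Suppose that $\tilde b\in H^2(T)$ satisfies $\tilde b(A)=0$ and $\tilde b^2=\vartheta\tilde\eta$, and that $\eta=\tilde\eta|_X$ has $\ev_!\pi^*\kappa(\eta)\ne0$. Then the forms $(f^k)^*\omega$, $k\in\bZ$, are pairwise non-isotopic.
\end{lem}

\begin{proof}
Otherwise some $f^k$ with $k>0$ is isotopic to a symplectomorphism. The $k$-fold cyclic cover $T_k$ of $T$ is then a symplectic fibre bundle over $S^1$, on which $\tilde b^2=k\vartheta\tilde\eta$. For a generic fibrewise $J$, the spheres of class $A$ in the fibres form a closed oriented manifold $\widetilde\cM$ of dimension $2n-3$, with $\cM$ as a regular fibre over $S^1$. Since $\tilde b(A)=0$, the class $\ev^*\tilde b$ is pulled back from $\widetilde\cM$, so $\kappa(\tilde b^2)=0$. Every $\zeta\in H^{2n-3}(X)$ extends to a class $\tilde\zeta$ on $T_k$, and
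\[
0=\int_{\widetilde\cM}\kappa(\tilde b^2)\,\kappa(\tilde\zeta)=\pm k\int_\cM\kappa(\eta)\,\kappa(\zeta)=\pm k\int_X\ev_!\pi^*\kappa(\eta)\cdot\zeta .
\]
This contradicts Poincar\'e duality.
\end{proof}

\section{The main examples}

Let $S^2\subset\mathfrak{su}(2)^*$ be the coadjoint orbit of area $2$, and let $\vol$ generate $H^3(SU(2);\bZ)$. Our first goal is the following statement.

\begin{prop}\label{prop:base}
In every even dimension at least $28$ there is a closed simply-connected monotone manifold $(B,\omega_B)$, a connected symplectic hypersurface $E\subset B$ which is a $\bP^3$-bundle over a manifold $Z$, and a map $g:Z\to SU(2)$, with the following properties. Write $e\in H^2(B)$ for the class dual to $E$, and $\ell$ for a line in a fibre of $E$.
\begin{enumerate}
\item[(a)] $E$ has a disc bundle neighbourhood $\{s\le5\}$ on which $\omega_B=\omega_E+d(s\alpha)$. Here $s$ is $\pi$ times the squared radius, and $\alpha$ is a connection form of period one on the normal circle bundle $N$, with $[d\alpha]=-e|_E$. Moreover $e(\ell)=-1$ and $\omega_E(\ell)=3$.
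\item[(b)] There are almost complex structures on $E$ and $Z$ for which the projection is holomorphic, with standard fibres. The first is compatible with $\omega_E+s\,d\alpha$ for all $s>-3$. The form $\omega_E-3\,d\alpha$ is the pullback of a symplectic form compatible with the second.
\item[(c)] The image of $H^3(B)$ in $H^3(E)=H^3(Z)\oplus e\,H^1(Z)$ lies in the second summand.
\item[(d)] The class $\xi=g^*\vol\in H^3(Z)$ is non-zero. If $K_c$ is the curvature of the connection $c\,g^{-1}dg$, then $\omega_E+s\,d\alpha+\langle u,K_c\rangle$ is non-degenerate on $E$ for all $s\in[3,4]$, all $c\in[0,1]$, and all $u$ in the ball bounded by $S^2$.
\end{enumerate}
\end{prop}

Taking the product of $B$, $E$ and $Z$ with a monotone projective space preserves all these properties. So it is enough to treat dimension $28$.

\subsection{A coadjoint orbit}\label{sec:orbit}

Give $\bR^{10}$ the quadratic form
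\[
q=z_1^2+\dots+z_8^2-\sqrt2\,(z_9^2+z_{10}^2),
\]
and let $v_1,\dots,v_{10}$ be the coordinate vectors, scaled so that $q(v_i)=\pm1$. Let $G\cong SO_0(8,2)$ be the identity component of $O(q)$, and $G'\cong SO_0(8,1)$ the stabiliser of $v_{10}$ in $G$. Let $r_*$ be the reflection in $v_{10}$. Then $G^+=G\cup r_*G$ is the group of isometries which preserve the orientation of positive 8-planes. It acts on the 28-manifold
\[
\cZ=G/(U(4)\times SO(2)),
\]
which parametrises positive 8-planes with a positively oriented orthogonal complex structure. This is an $SO(8)/U(4)$-bundle over the symmetric space $\mathcal D$ of $G$, so it is simply-connected. The fixed locus of $r_*$ is $\cZ'=G'/U(4)$, which fibres over hyperbolic space $\bH^8$.

Consider the left-invariant forms
\[
a_j=\frac1{2\pi}\bigl\langle d(\gamma v_{2j-1}),\gamma v_{2j}\bigr\rangle,\qquad \omega_\mu=d(\mu_1a_1+\dots+\mu_4a_4)\qquad(\gamma\in G,\ \mu\in\bR^4).
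\]
The form $\omega_\mu$ descends to the Kirillov--Kostant--Souriau form on the coadjoint orbit of $\mu$, for $G$ or for $G'$. When the stabiliser is compact, the tangent space to the orbit is the sum of the real root planes for the roots which are positive on $\mu$. Each plane has a unique compatible complex structure invariant under the compact maximal torus. Its weight is the root if the root is compact, and minus the root otherwise. These structures define an invariant almost complex structure, and the Chern form of the invariant connection is $\omega_\varrho$, where $\varrho$ is the sum of the weights; compare \cite{FP,DG}.

For $G$ and $\mu=(1,1,1,1)$, the relevant compact roots are $\varepsilon_i+\varepsilon_j$ with $1\le i<j\le4$. The non-compact ones are $\varepsilon_i\pm\varepsilon_0$, where $\varepsilon_0$ is the weight of $SO(2)$. So $\varrho=3\mu-2\mu=\mu$. Hence the $G^+$-invariant form $\omega_\cZ=\omega_{(1,1,1,1)}$ represents $c_1$ on the free part of any discrete quotient of $\cZ$.

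Let $b_\rho$ be the boost with $b_\rho v_1=\cosh\rho\,v_1+\sinh\rho\,v_{10}$, acting trivially on $\langle v_1,v_{10}\rangle^\perp$. Let $o\in\cZ$ be the base point, and put $\mathcal N=G'/U(3)$, with $U(3)$ acting on $v_3,\dots,v_8$. The map $(\gamma,\rho)\mapsto\gamma b_\rho o$ identifies $\mathcal N\times(0,\infty)$ with $\cZ\setminus\cZ'$. Indeed, the projection of $v_{10}$ to the positive 8-plane has length $\sinh\rho$, and when $\rho>0$ it determines the first vector of a unitary frame. Under this map $a_1$ pulls back to $\cosh\rho\cdot a_1$, and the other $a_j$ are unchanged. With $t=\cosh\rho-1$ we obtain
\begin{equation}\label{eq:normal}
\omega_\cZ=\omega_{(1,1,1,1)}+d(t\,a_1)\qquad\text{on }\mathcal N\times(0,\infty).
\end{equation}
Here $a_1$ is a connection form on the circle bundle $\mathcal N\to G'/(U(1)\times U(3))$. Thus $t$ generates a free circle action, whose reduced form is $\omega_{(1+t,1,1,1)}$. The reduced space is a $\bP^3$-bundle over $\cZ'$, in which a line has area $t$. Since $r_*b_\rho r_*=b_{-\rho}$, the reflection $r_*$ acts by the half-turn of this circle.

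\subsection{The lattice}\label{sec:lattice}

The Galois conjugate of $q$ is definite, so $\Gamma=O(q,\bZ[\sqrt2])\cap G^+$ is a cocompact lattice in $G^+$ \cite{BHC}. For an integer $m\ge3$, let $\Gamma(m)$ consist of the elements of $\Gamma\cap G$ congruent to $1$ modulo $m$. It is torsion-free and normal in $\Gamma$. Similarly, $\Gamma'(m)=\Gamma(m)\cap G'$ is a cocompact lattice in $G'$. In a cocompact lattice, the elements which move some point by at most a given distance form finitely many conjugacy classes. In particular, the injectivity radius of $\Gamma'(m)\backslash\bH^8$ tends to infinity with $m$.

Define $R$ by $\cosh R=9$. The \emph{tube} of $r_*$ is $\{\rho\le R\}=\{t\le8\}\subset\cZ$. By conjugation, every reflection in a negative vector has a tube. Normalise the metric on $\mathcal D$ so that $b_\rho$ translates its axis by $\rho$. Let $\mathcal F\subset\Gamma$ be the set of elements which move some point of $\mathcal D$ by at most $4R$. If the tubes of two reflections in $\Gamma$ meet, then their product lies in $\mathcal F$.

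The integral orthogonal group of $z_1^2-\sqrt2z_{10}^2$ is infinite. So we can choose a boost $b=b_\rho\in\Gamma$ whose trace exceeds the trace of every element of $\mathcal F$. Put $r=br_*$, which is again a reflection in a negative vector. For all large $m$:
\begin{itemize}
\item no non-trivial element of $\mathcal F$ is congruent to $1$ modulo $m$;
\item no element of $\mathcal F$ has trace congruent to $\tr b$ or $\tr b^2$ modulo $m$.
\end{itemize}
The products of distinct members of $\{r,\,r_*,\,rr_*r\}$ are conjugate to $b^{\pm1}$ or $b^{\pm2}$. Consequently:
\begin{equation}\label{eq:disjoint}
\text{distinct reflections in $\Gamma$, each congruent to $r$, $r_*$ or $rr_*r$, have disjoint tubes.}
\end{equation}

Let $\Lambda$ be the group generated by the $\Gamma(m)$-conjugates of $r$. The subgroup $\Lambda_0=\Lambda\cap\Gamma(m)$ has index two in $\Lambda$, and is normal in $\Gamma(m)$. By Borel density $r$ does not centralise $\Gamma(m)$, so $\Lambda_0$ is non-trivial, and hence infinite. Margulis' theorem \cite{Margulis} states that an infinite normal subgroup of a lattice in a simple Lie group of real rank at least two, with finite centre, has finite index. So $\Lambda_0$ is a cocompact lattice in $G$.

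\begin{lem}\label{lem:orbifold}
For large $m$, the compact orbifold $\Lambda\backslash\cZ$ has isotropy groups of order at most two, generated by reflections congruent to $r$. The images of the tubes of these reflections are pairwise disjoint or equal, and each is a quotient of the standard tube by $\langle r_*\rangle$ and a torsion-free cocompact lattice in $G'$. The image of the tube of $r_*$ is disjoint from them, and is the quotient of that tube by $\Lambda'=\Lambda_0\cap G'$.
\end{lem}

\begin{proof}
A non-trivial element of $\Lambda$ with a fixed point has finite order. It is therefore an involution in $r\Lambda_0$. Its trace is an integer in $[-10,10]$ congruent to $8$, so it is a reflection. Since it lies in $G^+$, it is the reflection in a negative vector.

Let $r'$ be such a reflection, or $r_*$. By \eqref{eq:disjoint}, an element of $\Lambda$ either commutes with $r'$ or moves its tube off itself. An element of $\Lambda_0$ commuting with $r'$ preserves a primitive integral normal vector up to sign. The sign is $+$ because $m\ge3$. The corresponding fixed locus in $\Lambda_0\backslash\cZ$ is closed, which gives cocompactness. Finally, no element of $r\Lambda_0$ commutes with $r_*$, since $b^2\not\equiv1$. The assertions about disjointness follow from \eqref{eq:disjoint}.
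\end{proof}

\begin{lem}\label{lem:VZ}
$H^3(\Lambda_0\backslash\cZ)=0$.
\end{lem}

\begin{proof}
The fibre $SO(8)/U(4)$ has only even cohomology, so it suffices to show that $H^1$ and $H^3$ of $\Lambda_0\backslash\mathcal D$ vanish. By Matsushima's formula and Vogan--Zuckerman \cite{VZ}, this cohomology is a sum of relative Lie algebra cohomology groups of modules $A_{\mathfrak q}$, indexed by elements $(c_0,c_1,\dots,c_4)$ of the compact Cartan subalgebra. Each such group lies in degrees $d,d+2,\dots$, where $d$ is the number of non-compact roots $\pm\varepsilon_i\pm\varepsilon_0$ which are positive on the element. If $c_0\ne0$ then $d\ge4$, and if $c_0=0$ then $d$ is even.
\end{proof}

The next lemma rests on the geodesic cycles of Millson and Raghunathan \cite{MR}. We recall their intersection argument. It uses the following fact from \cite{MR}: there is $m_0$ such that every integral isometry of $v_{10}^\perp$ congruent to $1$ modulo $m_0$ lies in the identity component $G'$.

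\begin{lem}\label{lem:small}
Let $\delta>0$. For every sufficiently large multiple $m$ of $m_0$, there is a smooth $\delta$-Lipschitz map $g:\Gamma'(m)\backslash\bH^8\to SU(2)$ with $g^*\vol\ne0$ in real cohomology.
\end{lem}

\begin{proof}
Let $\iota$ change the signs of $z_1,z_2,z_3$, and let $\iota'$ change the signs of $z_4,\dots,z_8$. Their fixed sets $\mathcal C,\mathcal C'\subset\bH^8$ cover closed submanifolds $C,C'$ of complementary dimension. An element of $\Gamma'(m)$ preserving a definite sublattice acts on it with finite order, hence trivially. So the vectors $v_i$ trivialise the normal bundles of $C$ and $C'$.

Suppose that $\mathcal C$ meets $\gamma\mathcal C'$, with $\gamma\in\Gamma'(m)$. Then $\iota\gamma\iota'\gamma^{-1}$ has finite order and its square lies in $\Gamma'(m)$. So $\iota$ and $\gamma\iota'\gamma^{-1}$ commute. Their $(-1)$-eigenspaces are independent, as one sees modulo $m$, and are therefore orthogonal. Thus $v_1,v_2,v_3,\gamma v_4,\dots,\gamma v_8$ are orthonormal integral vectors. Adjoin the generator of their orthogonal complement in the lattice which makes the determinant equal to one. This gives the columns of an integral isometry of $v_{10}^\perp$ congruent to $1$. It lies in $G'$, so the intersection is transverse and has the same sign as that of $\mathcal C$ with $\mathcal C'$. Hence $C\cdot C'\ne0$.

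Two distinct translates of $\mathcal C$ are fixed by involutions whose product is a non-trivial element of $\Gamma'(m)$. So $C$ has an embedded tubular neighbourhood of radius $L$, where $L\to\infty$ as $m\to\infty$. Normal exponential coordinates give a 1-Lipschitz map from this neighbourhood to the ball of radius $L$ in $\bR^3$. Collapsing the boundary of the ball gives a map $g$ with Lipschitz constant $O(1/L)$, and $g^*\vol$ is dual to $C$.
\end{proof}

\subsection{The base}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Take $m$ to be a large multiple of $m_0$. We make symplectic cuts \cite{Lerman} in $\Lambda\backslash\cZ$, using \eqref{eq:normal}. In each tube around a singular locus, remove $\{t<2\}$ and collapse the circles in $\{t=2\}$. The effective circle action there is free, and has moment map $t/2$. In the tube of $r_*$, do the same at $t=3$. The result is a closed symplectic manifold $B$, with exceptional divisors $E_i$ from the singular loci and $E$ from $r_*$. The divisor $E$ is a $\bP^3$-bundle over $Z=\Lambda'\backslash\cZ'$.

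Put $s=t-3$ and $\alpha=a_1$. Then $\omega_E+s\,d\alpha=\omega_{(4+s,1,1,1)}$, which gives (a). For (b), use the invariant almost complex structures of \S\ref{sec:orbit}. They depend only on the signs of the roots on $(4+s,1,1,1)$. These signs are constant for $s>-3$, and agree with those at $s=-3$ for the roots not in $\mathfrak u(4)$.

The class $[\omega_B]-c_1(B)$ vanishes on the complement $B^\circ$ of the divisors, so it is a linear combination of their dual classes. A line in $E_i$ has area $2$ and normal degree $-2$, so its Chern number is $4-2=2$. A line in $E$ has area $3$ and normal degree $-1$, so its Chern number is $3$. Hence all the coefficients vanish, and $B$ is monotone.

The manifold $B^\circ$ is diffeomorphic to the free quotient by $\Lambda$ of the complement in $\cZ$ of a locally finite union of submanifolds of codimension $8$. So $\pi_1(B^\circ)=\Lambda$. The meridians of the $E_i$ represent the conjugacy classes of reflections in $\Lambda$. These generate $\Lambda$, so $B$ is simply-connected. By Lemma \ref{lem:VZ} we also have $H^3(B^\circ)=0$. Thus $H^3(B)$ is spanned by the Gysin images of the groups $H^1(E_i)$ and $H^1(E)=H^1(Z)$, which gives (c).

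Finally, pull back the map of Lemma \ref{lem:small} along $Z\to\Lambda'\backslash\bH^8\to\Gamma'(m)\backslash\bH^8$. The second map is a finite cover. The first is a bundle with a class of degree two whose top power is non-zero on the fibres. Both are injective on cohomology, so $\xi\ne0$. The curvature $K_c=(c^2-c)\,g^{-1}dg\wedge g^{-1}dg$ has norm $O(\delta^2)$. The forms $\omega_{(4+s,1,1,1)}$ are homogeneous, so for $s\in[3,4]$ they remain non-degenerate under perturbations of a size independent of $m$. Taking $\delta$ small gives (d).
\end{proof}

\subsection{A sphere bundle}

Use coordinates $(h,\varphi)\in[-1,1]\times\bR/\bZ$ on $S^2$, with $\omega_{S^2}=dh\wedge d\varphi$. Let
\[
\pr:X=\bP(\cO\oplus\cO(2E))\longrightarrow B,
\]
which is trivialised over $B\setminus E$. Choose a function $\chi(s)$ with values in $[0,2]$ and $|\chi'|<1$, equal to $2$ near $s=0$ and to $0$ for $s\ge3$. The closed form
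\[
\tau=d\bigl(h\,(d\varphi+\chi\alpha)\bigr)
\]
extends smoothly over $X$, as the coupling form of a connection on $\cO(2E)$. Put $\omega^\epsilon=\omega_B+\epsilon\tau$. Over $\{s\geq3\}$ and outside the disc bundle this is a product form. Over the disc bundle,
\[
\omega^\epsilon=\omega_E+(s+\epsilon h\chi)\,d\alpha+(1+\epsilon h\chi')\,ds\wedge\alpha+\epsilon\,dh\wedge(d\varphi+\chi\alpha).
\]
Since $s+\epsilon h\chi\ge-2$, property (b) shows that $\omega^\epsilon$ is symplectic for $0<\epsilon\le1$. Write $\omega=\omega^1$.

Let $x$ and $x'$ be dual to the disjoint sections $\Sigma_+=\{h=1\}$ and $\Sigma_-=\{h=-1\}$. The normal bundle of $\Sigma_-$ has class $2e$, which is also the class of $\tau|_{\Sigma_-}$. Therefore
\begin{equation}\label{eq:classes}
xx'=0,\qquad x'-x=2e,\qquad x+x'=[\tau].
\end{equation}
The sum $x+x'$ is the Euler class of the vertical tangent bundle, so $(X,\omega)$ is monotone. It is also simply-connected. Let $\sigma:E\to\Sigma_-$ be the inclusion over $E$, and let $A=[\sigma(\ell)]$. Then
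\[
\omega(A)=c_1(A)=1,\qquad x(A)=0,\qquad x'(A)=-2,\qquad e(A)=-1.
\]

\subsection{Twisting along a neck}

Let $W=\pr^{-1}\{s\le4\}$, and call $N\times[3,4]\times S^2\subset W$ the \emph{neck}. On the neck define the family twist
\[
f(\nu,s,u)=(\nu,s,g(\nu)\cdot u),
\]
where $g$ is pulled back from $Z$ to $N$.

\begin{lem}\label{lem:moser}
There is a smooth family of diffeomorphisms $\phi_\epsilon$ of the neck, for $\epsilon\in[0,1]$, which preserve $s$ and satisfy $\phi_0=f$ and $\phi_\epsilon^*\omega^\epsilon=\omega^\epsilon$.
\end{lem}

\begin{proof}
We have $f^*\omega_{S^2}=\omega_{S^2}+d\theta$ with $\theta=\pm\langle u,g^{-1}dg\rangle$. The form $\omega_{S^2}+c\,d\theta$ is the coupling form of the connection $c\,g^{-1}dg$. On the horizontal spaces of that connection, the form
\[
\Omega_{\epsilon,c}=\omega_B+\epsilon(\omega_{S^2}+c\,d\theta)
\]
restricts to $\omega_B\pm\epsilon\langle u,K_c\rangle$. By (d) this is non-degenerate for all $\epsilon,c\in[0,1]$. Since $\theta$ vanishes on vertical vectors, there is a unique horizontal field $V_{\epsilon,c}$ with $\iota_{V}\Omega_{\epsilon,c}=-\epsilon\theta$. It depends smoothly on $\epsilon\in[0,1]$ and vanishes at $\epsilon=0$.

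Let $\partial$ generate the circle action on $N$. Since $g$ is invariant, we have $\theta(\partial)=0$ and $\iota_\partial\Omega_{\epsilon,c}=-ds$. Hence $ds(V)=0$. The levels of $s$ are compact, so the flow in $c$ exists up to time one. Its time-one map $\psi_\epsilon$ satisfies $\psi_\epsilon^*f^*\omega^\epsilon=\omega^\epsilon$. Put $\phi_\epsilon=f\psi_\epsilon$.
\end{proof}

\begin{lem}\label{lem:extend}
There is $k_0>0$ such that, for every multiple $k$ of $k_0$, the map $f^k$ extends to a fibrewise rotation $\hat f_k$ of $W$.
\end{lem}

\begin{proof}
Let $\mathcal G\to B$ be the bundle of groups with fibre $SU(2)$ which acts on the fibres of $X$. We must extend the section $g^k$ from $N$ over the disc bundle $\Delta=\{s\le3\}$. As $\mathcal G$ is an oriented $S^3$-bundle with an identity section, $\vol$ extends to a class on $\mathcal G$ vanishing on that section. The first obstruction to extending $g$ lies in $H^4(\Delta,N;\bZ)$, and its real image is the coboundary of $\xi|_N$. This is zero, because $\xi$ extends over $\Delta$. The higher obstructions have coefficients in the finite groups $\pi_i(S^3)$, $i\ge4$. Raising a partial section to the $j$-th power multiplies its obstruction by $j$. So a power of $g$ extends, and then so do its powers.
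\end{proof}

Let $\beta:[3,4]\to[0,1]$ equal $0$ near $3$ and $1$ near $4$. For a positive multiple $k$ of $k_0$, define a diffeomorphism $F_{k,\epsilon}$ of $W$ as follows. It equals $\hat f_k$ over $\{s\le3\}$, and equals $(\phi_{\epsilon\beta(s)})^k$ on the level $s\in[3,4]$. Near $\partial W$ it preserves $\omega^\epsilon$, so the following definition makes sense.

\begin{defn}
Let $\omega_k^\epsilon$ be the symplectic form on $X$ which equals $F_{k,\epsilon}^*\omega^\epsilon$ on $W$ and $\omega^\epsilon$ outside $W$. Put $\omega_k=\omega_k^1$.
\end{defn}

\begin{prop}\label{prop:deform}
Each $\omega_k$ is cohomologous and deformation equivalent to $\omega$. In particular it is monotone.
\end{prop}

\begin{proof}
The difference $\omega_k-\omega$ is supported in the interior of $W$. By the Thom isomorphism its class is a multiple of $e$. The map $F_{k,1}$ is isotopic to $\hat f_k$. The latter acts trivially on $H^2(W)$, which is spanned by pullbacks from the base and the vertical Euler class. So the difference vanishes on $A$, and is zero in cohomology.

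The family $F_{k,\epsilon}$ is smooth up to $\epsilon=0$, where it covers the identity of the base. Hence $\omega_k^\epsilon=\omega_B+\epsilon\tau_\epsilon$, for closed forms $\tau_\epsilon$ depending smoothly on $\epsilon\in[0,1]$. The restriction of $F_{k,\epsilon}^*\omega_B$ to a fibre is $O(\epsilon^2)$, so $\tau_0$ restricts to $\omega_{S^2}$ on every fibre. For small $\epsilon$, all the forms $\omega_B+\epsilon((1-c)\tau_\epsilon+c\tau)$ with $c\in[0,1]$ are therefore symplectic, by Thurston's argument \cite{MS1}. We obtain a path
\[
\omega_k\ \longrightarrow\ \omega_k^\epsilon\ \longrightarrow\ \omega^\epsilon\ \longrightarrow\ \omega
\]
of symplectic forms.
\end{proof}

\section{Applications}

\subsection{Monotone forms}

We compute the invariants of \S\ref{sec:areaone} for the class $A$ and the relation $xx'=0$.

\begin{prop}\label{prop:compute}
For the form $\omega_k$ we have $P_A=-x'e$. For every trivialisation of the relation,
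\[
U_A=\pm k\,\sigma_!\xi ,
\]
and $\sigma_!\xi$ is a non-zero integral class in $H^7(X)$.
\end{prop}

\begin{proof}
\emph{The moduli space.} Choose an $\omega$-compatible $J$ which is invariant under rotation in $\varphi$, makes $\pr^{-1}(E)$ complex, and restricts on $\sigma(E)$ to the structure in (b). This is possible because $\sigma^*\omega=\omega_E-2\,d\alpha$. The section $\Sigma_-$ is fixed by the rotation, so it is also complex. Put $F=F_{k,1}$, and extend $F^*J$ from $W$ to an $\omega_k$-compatible structure $J_k$ on $X$.

Since $e(A)<0$, positivity of intersections forces every $J_k$-sphere in class $A$ into $\pr^{-1}(E)$. Its image under $F$ is a $J$-sphere on which $x'$ has degree $-2$, so that image lies in $\sigma(E)$. The form $\omega_E-3\,d\alpha=\sigma^*\omega-d\alpha$ has integral $1-1=0$ over it. By (b), it is a line in a fibre of $E\to Z$. Thus $\cM_A(J_k)$ is the $Gr(2,4)$-bundle of such lines. Its evaluation map is $\sigma_k\circ\ev_E$, where $\sigma_k=\hat f_k^{-1}\sigma$ and $\ev_E:\cE\to E$ is the tautological map.

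Along a line, the linearised operator on $TX$ is filtered with four graded pieces. These are the standard operators on $T\bP^3$ and on the trivial bundle $TZ$, an operator on the normal line $\cO(-1)$ to $\pr^{-1}(E)$, and an operator on the normal line $\cO(-2)$ to $\Sigma_-$. The first two are onto and the third is bijective. The last is complex linear, by circle invariance, and is injective. So $J_k$ is clean. The obstruction bundle is the line bundle with fibres $H^1(\ell,\cO(-2))$. On each $Gr(2,4)$ it is the determinant of the tautological bundle, so its Euler class is minus the Pl\"ucker class. Also $c_1(X)$ restricts to the hyperplane class on each $\bP^3$, so $\kappa(c_1^2)$ restricts to the Pl\"ucker class.

The fibres of $\ev_E$ are the planes of lines through a point. The product of the Euler class and $\kappa(c_1^2)$ integrates to $-1$ over them. Moreover $(\sigma_k)_!=\sigma_!$, since both sections are dual to $x'$ in $\pr^{-1}(E)$. We conclude that $P_A=-\sigma_!1=-x'e$, and that
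\begin{equation}\label{eq:U}
U_A=-\sigma_!\fv_0\qquad\text{whenever }\fu=\ev_E^*\fv_0 .
\end{equation}

\emph{The secondary class.} Extend $\sigma_k$ over $\Delta=\{s\le3\}$ as the section $\hat f_k^{-1}(\Sigma_-)$. The pullback of $x$ to $\Delta$ is exact, say equal to $d\lambda$. Put
\[
\fv=[y-\lambda\wedge x']\in H^3(\Delta)=H^3(Z)\oplus e\,H^1(Z).
\]
The class $x'$ pulls back to $2e$, and $\pi_!$ kills classes from $Z$. So $\fu=\ev_E^*\fv_0$, where $\fv_0$ is the component of $\fv$ in $H^3(Z)$. Since $H^1(B)=0$ we have $H^3(X)=H^3(B)$. By (c) and Lemma \ref{lem:choices}, $\fv_0$ does not depend on the trivialisation.

We may therefore take $y=0$, with $x$ and $x'$ Thom forms of disjoint support which are pulled back from $S^2$ on the neck. The kernel of $H^3(\Delta)\to H^3(N)$ is $e\,H^1(Z)$, so $\fv_0$ is determined by $\fv|_N$. Over $N$ the section is the composite
\[
N\xrightarrow{\ g^{-k}\ }SU(2)\longrightarrow S^2,
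\]
where the second map is the Hopf map. As $x'$ is exact on $N$, we may take $\lambda|_N$ to be pulled back from $SU(2)$. There the integral of $\lambda\wedge x'$ is the Hopf invariant $\pm1$. So $\fv_0=\pm k\xi$, and \eqref{eq:U} gives the formula for $U_A$.

Finally, the restriction of $\pr_!\sigma_!\xi$ to $E$ is $e\xi$. This is non-zero by (d) and the Leray--Hirsch theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $B$ of dimension $2n-2$. By Proposition \ref{prop:deform}, it is enough to show that each symplectomorphism type occurs only finitely often among the $\omega_k$.

Suppose instead that there are symplectomorphisms $\psi_k:(X,\omega_k)\to(X,\omega_l)$ for a fixed $l$ and infinitely many $k$. Since $P_A\ne0$, the classes $(\psi_k)_*A$ lie in a finite set. The non-zero polynomial $a\mapsto\int_Xa^n$ on $H^2(X)$ vanishes on the hyperplane $H^2(B)$, and it can vanish on only finitely many hyperplanes. So the images of $H^2(B)$ under the $\psi_k$ also lie in a finite set. Hence, for some $k\ne k'$, there is a symplectomorphism $\psi:(X,\omega_k)\to(X,\omega_{k'})$ which preserves $A$ and $H^2(B)$. It preserves areas, so it also fixes the class of a fibre of $\pr$.

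Put $c_{\mathrm v}=x+x'$. By \eqref{eq:classes} we have $c_{\mathrm v}^2=4e^2$. In view of the decomposition $H^4(X)=H^4(B)\oplus c_{\mathrm v}H^2(B)$, this makes $c_{\mathrm v}$ the only class of degree $2$ on the fibre whose square lies in the span of $H^2(B)\cdot H^2(B)$. So $\psi^*c_{\mathrm v}=c_{\mathrm v}$. Next, $\psi^*$ fixes
\[
P_A=-\tfrac12c_{\mathrm v}e-e^2 .
\]
Comparing coefficients of $c_{\mathrm v}$ gives $\psi^*e=e$. Thus $\psi^*$ fixes $x$ and $x'$, and carries trivialisations of $xx'=0$ to trivialisations. Proposition \ref{prop:compute} now gives
\[
k'\,\psi^*(\sigma_!\xi)=\pm k\,\sigma_!\xi .
\]
A diffeomorphism preserves the divisibility of a non-zero integral class. So $k=k'$, a contradiction.
\end{proof}

\subsection{Linked tori}

\begin{proof}[Proof of Theorem \ref{thm:six}]
First let $n=3$. Take a rational elliptic surface $M$ with an integral K\"ahler form, multiplied by a large integer. A regular fibre then has a symplectic neighbourhood $T^2\times D$, where $D\subset\bC$ is a large round disc and
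\[
T^2=\bR/\bZ\times\bR/a\bZ,\qquad\omega_M=d\theta\wedge d\theta'+\omega_\bC .
\]
The map
\[
\Phi(\theta,\theta',z)=(\theta,\ \theta'+\pi|z|^2,\ e^{2\pi i\theta}z)
\]
is a symplectomorphism of $T^2\times D$ preserving $|z|$. Choose three discs $D_1,D_2,D_3\subset D$ of area $2$, with centres $z_1=0$, $z_2$ and $z_3$, on which $|z|$ has disjoint and increasing ranges. For $k>0$, the tori
\[
T_1=T^2\times\{0\},\qquad T_2=\Phi^k(T^2\times\{z_2\}),\qquad T_3=T^2\times\{z_3\}
\]
have disjoint neighbourhoods, each identified symplectically with $T^2\times D_i$.

\emph{The manifolds.} Give $S^2$ a K\"ahler form of area $2$ which is flat on a disc of area $3/2$ centred at a point $p$. Then $D_i\times S^2$ contains a standard ball of capacity greater than $1$ centred at $(z_i,p)$. Its blow-up with weight $1$ is a K\"ahler form on the complex blow-up \cite[\S7.1]{MS1}. Taking products with $T^2$, we obtain the blow-up $(X_k,\omega_k)$ of $M\times S^2$ along the three tori $T_i\times\{p\}$. It is simply-connected, and $[\omega_k]$ is integral. Let $\pr:X_k\to M$ be the projection, and let $E_i$ be the exceptional divisors.

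Now shrink the weights. Move $T_2\times\{p\}$ to $T_2\times\{p'\}$ for some $p'\neq p$, and straighten it through the symplectic tori
\[
\{(\theta,\theta',\,c\,e^{2\pi ik\theta}z_2)\}\times\{p'\},\qquad c\in[0,1].
\]
Then translate it to $T^2\times\{z_2\}\times\{p\}$ in the complement of the other two centres. Blowing up this isotopy with small weights identifies all the $X_k$ with one manifold, on which the $\omega_k$ are deformation equivalent. They all represent $[\omega_M]+[\omega_{S^2}]-\sum[E_i]$.

\emph{The invariant.} Let $A_i$ be the class of an exceptional sphere in $E_i$, and let $A_1'=[S^2]-A_1$. These four classes have area and Chern number one. Extend the product complex structures on the three neighbourhoods to a compatible almost complex structure on $M$. This induces a compatible $J$ on $X_k$ for which $\pr$ is holomorphic. Spheres in the four classes have zero $\omega_M$-area, so they are components of reducible fibres. Their normal bundles are $\cO\oplus\cO(-1)$, so they are regular. Hence $\cM_{A_i}=T_i$ and $\cM_{A_1'}=T_1$. We have $D_{A_i}=[E_i]$ and $D_{A_1'}=[E_1']$, where $\pr^{-1}(T_1)=E_1\cup E_1'$.

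Since the centres have trivial normal bundles, $[E_i]^2=-[T_i\times p]$. So the classes
\[
x=[E_2]+[E_3],\qquad x'=[E_2]-[E_3]
\]
satisfy $xx'=0$. Both vanish on $A_1$ and $A_1'$. Let $j_!$ and $j'_!$ be the maps $H^1(T_1)\to H^3(X_k)$ defined by pulling back to $E_1$ and $E_1'$ and pushing forward. Their sum factors through $H^3(M)=0$. Therefore
\[
H_{A_1}-H_{A_1'}=j_!(\fh_{A_1}+\fh_{A_1'}).
\]

Represent $[E_2]$ and $[E_3]$ by Thom forms $\tau_2$ and $\tau_3$ with small supports, and let $y$ be any primitive of $\tau_2^2-\tau_3^2$. Near $\pr^{-1}(T_1)$ the forms $x$ and $x'$ vanish, and $y$ is closed. For a loop $\gamma\subset T_1$, let $\gamma'$ be a small push-off, bounding a surface $S$ in $M$ transverse to the $T_i$. By Stokes' theorem,
\[
\langle\fh_{A_1}+\fh_{A_1'},\gamma\rangle=\int_{\pr^{-1}(\gamma')}y=\int_{\pr^{-1}(S)}(\tau_2^2-\tau_3^2)=S\cdot T_3-S\cdot T_2 .
\]
This does not depend on $y$. It is the linking number of $\gamma$ with the null-homologous cycle $T_3-T_2$. To compute it, translate $\gamma$ outwards along a ray in $D$ which misses $z_3$, until it is disjoint from a 3-chain in $T^2\times D$ bounded by $T_3-T_2$. The $\theta$-circle crosses $T_2$ exactly $k$ times, always with the same sign. A generic $\theta'$-circle does not cross it. Thus, for every trivialisation,
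\begin{equation}\label{eq:link}
H_{A_1}-H_{A_1'}=\pm k\,j_![d\theta].
\end{equation}
By the blow-up formula, $j_![d\theta]$ is a primitive integral class.

\emph{Conclusion.} Suppose infinitely many $X_k$ were symplectomorphic to one of them. The images of $(A_1,A_1',A_2,A_3)$ would lie in a finite set, since these classes have $D_A\ne0$. So for some $k\ne k'$ there would be a symplectomorphism $X_k\to X_{k'}$ matching the four classes. It would also match $D_{A_2}$ and $D_{A_3}$, hence $x$ and $x'$, and hence the classes \eqref{eq:link}. This is impossible, as their divisibilities differ. So a subsequence of the $\omega_k$ has the required properties.

For $n>3$, take the product with $\bP^{n-3}$ and an integral Fubini--Study form. Each moduli space is multiplied by $\bP^{n-3}$, the invariants are pulled back, and the same argument applies.
\end{proof}

\subsection{A Fano 3-fold}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
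Write
\[
X=\{(u,v,p)\in\bP^1\times\bP^1\times\bP^2:\ u^TQ(p)\,v=0\},
\]
where $Q$ is a general $2\times2$ matrix of quadratic forms. Let $b_1,b_2,h$ be the hyperplane classes. Then $c_1(X)=b_1+b_2+h$ is ample; let $\omega$ be a K\"ahler form in this class. Forgetting $v$ exhibits $X$ as the blow-up of $Y=\bP^1\times\bP^2$ along the curve $\Sigma=\{u^TQ(p)=0\}$. This curve is a complete intersection of two divisors of class $L=b_1+2h$, and it projects isomorphically to the smooth quartic $\{\det Q=0\}$. If $E$ is the exceptional divisor, then $b_2=L-[E]$.

Let $A$ be the class of the exceptional spheres $\bP^1\times\{v\}\times\{p\}$ of the other blow-down, which forgets $u$. Then $c_1(A)=1$ and $b_2(A)=0$. These are all the spheres in class $A$, they are regular, and they are parametrised by the same quartic. Each meets $E$ once, transversally. Let $j_!:H^1(\Sigma)\to H^3(X)$ be defined by pulling back to $E$ and pushing forward. Then $\kappa(j_!\theta)=\theta$. The blow-up formula for the other blow-down shows that
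\begin{equation}\label{eq:nonzero}
\ev_!\pi^*\kappa(j_!\theta)\neq0\qquad\text{for all }0\ne\theta\in H^1(\Sigma).
\end{equation}

We now move $\Sigma$ around a loop in $Y$. Choose a non-separating annulus $\mathcal A\subset\Sigma$ avoiding the ramification points of $u:\Sigma\to\bP^1$, and let $\theta\in H^1(\Sigma)$ be dual to its core. There is a based loop of maps $p_t:\Sigma\to\bP^2$, equal to $p$ outside $\mathcal A$, along which $h$ pulls back to
\[
h|_\Sigma+\vartheta\theta\in H^2(S^1\times\Sigma).
\]
To construct it, deform $p$ to be constant on a smaller annulus $S^1\times[0,1]$. Then insert a generator of $\pi_2(\bP^2)$ in the square formed by $[0,1]$ and the loop parameter, and deform back.

The maps $(u,p_t):\Sigma\to Y$ are immersions. The pairs of distinct points with the same value of $u$, one of which lies in $\mathcal A$, form a surface. Together with $t$ this gives three parameters, whereas the diagonal in $\bP^2\times\bP^2$ has codimension four. So after a small perturbation near $\mathcal A$, all the maps $(u,p_t)$ are embeddings. For $K\gg0$ their images are symplectic for $K\omega_{\bP^1}+\omega_{\bP^2}$. They sweep out a submanifold $\mathcal S\cong S^1\times\Sigma$ of $S^1\times Y$.

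Blow up $\mathcal S$ fibrewise, with a small constant weight. This gives a bundle $T\to S^1$ of symplectic manifolds with locally constant cohomology class. Its fibre over the base point can be identified with $X$, equipped with a K\"ahler form $\omega'$. By Moser's theorem, $T$ is the mapping torus of a symplectomorphism $f$ of $(X,\omega')$. The blow-up formula shows that $H^*(T)\to H^*(X)$ is onto, so $f$ acts trivially on cohomology. The forms $(f^k)^*\omega$ are therefore cohomologous. They are K\"ahler for the pulled-back complex structures. They are also deformation equivalent, since pulling back the segment from $\omega$ to $\omega'$ joins each of them to $\omega'$.

Let $\tilde E\subset T$ be the exceptional divisor, let $\mathcal V$ be the normal bundle of $\mathcal S$, and put $\tilde b=L-[\tilde E]$. Using $[\tilde E]^2=j_!c_1(\mathcal V)-[\mathcal S]$, we find
\[
\tilde b^2=(L^2-[\mathcal S])+j_!\bigl(c_1(\mathcal V)-2L\bigr).
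\]
The first term lies in $H^4(S^1\times Y)=H^4(Y)$, and vanishes because $[\Sigma]=L^2$. For the second, note that $c_1(\mathcal V)=2b_1+3h-c_1(T\Sigma)$, and that $c_1(T\Sigma)=-h|_\Sigma$ for a plane quartic. Hence, on $\mathcal S$,
\[
c_1(\mathcal V)-2L=-h-c_1(T\Sigma)=-\vartheta\theta .
\]
So $\tilde b^2=\pm\vartheta\cdot j_!\theta$. By \eqref{eq:nonzero} and Lemma \ref{lem:torus}, the forms $(f^k)^*\omega$ are pairwise non-isotopic. The hypotheses of that lemma persist for $f\times\mathrm{id}$ on $X\times\bP^{n-3}$, which proves the theorem for all $n\geq3$.
\end{proof}

\end{document}
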